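\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\renewcommand{\O}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\Ent}{\mathrm{Ent}}
\numberwithin{equation}{section}

\begin{document}

\title{Galois groups of random polynomials and rational points\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
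\maketitle

\begin{abstract}
Let $q$ be a fixed prime power. We show that a system of equations over $\F_q[t]$, with boundedly many unknowns and of bounded degree in them, has at most $q^{e+o(d)}$ solutions of degree $\le d$ whose space of first order deformations has dimension $\le e$. We give three applications. In characteristic $p>n$, a random monic polynomial of degree $n$ and height $\le H$ has Galois group $A_n$ with probability at most $H^{-(n-1)/2+o(1)}$. Every Fano variety over every global function field has $O(B^{1+\varepsilon})$ free rational points of anticanonical height $\le B$. Finally, for every odd $q$, every smooth cubic surface over $\F_q(t)$ has $O(B^{1+\varepsilon})$ rational points of height $\le B$ outside its lines, as conjectured by Batyrev and Manin.
\end{abstract}

\section{Introduction}

Let $f=x^n+a_{n-1}x^{n-1}+\ldots+a_0\in\Z[x]$ have independent coefficients, uniform in $\{-H,\ldots,H\}$, and let $G_f$ be its Galois group. The hardest step in showing that $G_f$ is usually $S_n$ is to bound the probability that $G_f=A_n$, that is, to count square values of the discriminant.

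In the \emph{restricted coefficients model} ($H$ fixed, $n\to\infty$) this step was carried out for the analogous model over $\F_q[t]$ by Entin \cite{Ent24}, building on Entin--Popov \cite{EnPo23}, and over $\Z$ for large $H$ by Blachar, Breuillard and Kozma \cite{BBK26}. In the \emph{large box model} ($n$ fixed, $H\to\infty$) Bhargava \cite{Bha25} proved $\P(G_f=A_n)=O(H^{-1})$, and Anderson et al.\ \cite{ACD26} recently obtained $O(H^{-1-1/440})$ for $n\ge40$. The truth should be far smaller: Bary-Soroker, Ben-Porath and Matei \cite{BBM24} conjecture the bound $O(H^{-n/2+\varepsilon})$ for $n\ge4$. Over $\F_q[t]$, Hilbert's irreducibility theorem \cite{BaEn21} gives $O(H^{-1/2}\log H)$. We know of no bound in either setting whose exponent tends to $-\infty$ with $n$.

Our first theorem is the function field analog of the conjectured bound, up to a factor $H^{1/2}$. Throughout, $d\ge16$ and
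$$\eta(d)=\sqrt{\log\log d/\log d}.$$

\begin{thm}\label{thm: galois}
Let $n\ge2$ and let $q$ be a power of a prime $p>n$. Let $f=x^n+\sum_{i<n}a_i(t)x^i$, where the $a_i\in\F_q[t]$ are independent and uniform among polynomials of degree $\le d$. Put $H=q^d$. Then
$$\P(0\ne\disc f=\const\cdot\square)\le H^{-\frac{n-1}2+O_n(\eta(d))}.$$
In particular this bound holds for $\P(G_f=A_n)$.
\end{thm}

For even $n$ the polynomials $g(x^2)$ with $g(0)$ a square give the lower bound $\gg H^{-(n+1)/2}$, as in \cite{BBM24}. So the exponent is then within $1$ of the truth.

We deduce Theorem \ref{thm: galois} from a general counting theorem, which is the main result of the paper. The solutions of degree $\le d$ of a system over $\F_q[t]$ are the $\F_q$-points of a scheme cut out by $O(d)$ equations. By B\'ezout's theorem its components of dimension $\le e$ have at most $C^dq^e$ points. This gives good bounds when $q$ is large (see \cite{Gla25}), but for fixed $q$ the factor $C^d$ is a fixed power of the height. We remove this factor, measuring dimension by tangent spaces.

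For $\bd\in\Z^n$ let $V(\bd)=\{x\in\F_q[t]^n:\deg x_i\le d_i\text{ for all }i\}$.

\begin{thm}\label{thm: main}
Let $q$ be any prime power and $n,D\ge1$. Let $F_1,\ldots,F_m\in\F_q[t][x_1,\ldots,x_n]$ have degree $\le D$ in $x$ and degree $\le Dd$ in $t$, and let $d_1,\ldots,d_n\le Dd$. For a common zero $x\in V(\bd)$ put
$$T_x=\{v\in V(\bd):\nabla F_l(x)\cdot v=0\text{ for all }l\}.$$
Then for every $e\ge0$,
$$\bigl|\{x\in V(\bd):F_1(x)=\ldots=F_m(x)=0,\ \dim_{\F_q}T_x\le e\}\bigr|\le q^{e+O_{n,D}(d\eta(d))}.$$
\end{thm}

The natural setting for this result is the conjecture of Batyrev and Manin \cite{BaMa90}. It predicts that a Fano variety has $O(B^{1+\varepsilon})$ points of anticanonical height $\le B$ once accumulating subvarieties are removed. Peyre \cite{Pey17} proposed to discard instead the points that are not sufficiently free. In that formulation we obtain the upper bound in complete generality.

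Let $X$ be a smooth projective variety over the function field of a smooth projective curve $C/\F_q$. Fix a projective model of $X$ over $C$ and a vector bundle $\T$ on it extending the tangent bundle of $X$. A rational point $x$ is a section of the model. We call it \emph{free} if $x^*\T$ has no quotient of negative degree.

\begin{thm}\label{thm: free}
Let $h$ be a logarithmic height on $X$ attached to an ample line bundle. The number of rational points with $h(x)\le d$ and $h^0(C,x^*\T)\le e$ is at most $q^{e+O(d\eta(d))}$. In particular, if $X$ is Fano, it has $O(B^{1+\varepsilon})$ free points of anticanonical height $\le B$. The implicit constants may depend on the model, $\T$, $h$ and $\varepsilon$.
\end{thm}

For cubic surfaces we can also count the points that are not free.

\begin{thm}\label{thm: cubic}
Let $q$ be odd and let $X\subset\P^3$ be a smooth cubic surface over $\F_q(t)$. The number of rational points of height $\le B$ that lie on no line of $X$ is $O_{X,\varepsilon}(B^{1+\varepsilon})$.
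\end{thm}

Heath-Brown \cite{HB98} obtained the exponent $4/3$ over $\mathbb Q$ under a hypothesis on ranks of elliptic curves. Glas and Hochfilzer \cite{GlHo24} obtained it unconditionally over function fields of characteristic $>3$. Exponents approaching $1$ as $q\to\infty$ were obtained by Glas \cite{Gla25} for surfaces defined over $\F_q$, and in \cite{LG26} in large characteristic.

\begin{rem}
The error term in Theorem \ref{thm: main} cannot be $o(d/\log d)$. For $d=q^j$ and a suitable $\bd$, the equation $x_1x_2=t^d-t$ has at least $2^{d/j}/(d+1)$ solutions with $\dim T_x=1$. Over $\overline\F_q$ it has exponentially many such solutions, so no estimate for the degree of the scheme of solutions could prove the theorem.
\end{rem}

\begin{rem}
We do not know whether $\dim T_x$ can be replaced by the local dimension of the scheme of solutions. The proof differentiates with respect to $t$, and it gives nothing over $\Z$.
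\end{rem}

\section{Outline of the proof}

\subsection{Notation and conventions}

We write $R=\F_q[t]$, $K=\F_q(t)$ and $\O_\infty=\{a\in K:\deg a\le0\}$. The Hasse derivatives $a^{[j]}$ of $a\in K$ are defined by $a(t+u)=\sum_ja^{[j]}u^j$. They preserve $R$, and $\deg a^{[j]}\le\deg a$.

We regard $V(\bd)$ as the space of sections of the bundle $\V(\bd)=\bigoplus\O(d_i)$ on $\P^1$, whose generic fiber is $K^n$. Every subspace of $K^n$ is the generic fiber of a unique subbundle. Every vector bundle on $\P^1$ is a sum of line bundles. The order of vanishing of a polynomial $P$ at a point $z$ is $\mult_zP$.

In \S\S2--5 implicit constants depend only on $n$ and $D$. We may assume that $d$ is large, since otherwise Theorem \ref{thm: main} follows from the trivial bound $|V(\bd)|$.

\subsection{Outline of the proof of Theorem \ref{thm: main}}

We first split the solutions into families in which the tangent bundle is negative and balanced. Given polynomials $G_1,\ldots,G_r$ and a point $y$, let $\T_y(\bc)$ be the subbundle of $\V(\bc)$ with generic fiber $\{v:\nabla G_l(y)\cdot v=0\text{ for all }l\}$.

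\begin{defi}
Let $1\le s\le d$ be an integer. A set $S\subset R^n$ is \emph{$s$-rigid} if there exist $G_1,\ldots,G_r\in R[x_1,\ldots,x_n]$, of degree $O(1)$ in $x$ and $O(d)$ in $t$, and $\bc\in\Z^n$ with $-s\le c_i\le O(d)$, such that for every $y\in S$:
\begin{enumerate}
\item[(a)] $y\in V(\bc)$ and $G_1(y)=\ldots=G_r(y)=0$;
\item[(b)] $(\partial_iG_l(y))_{l,i\le r}$ is an invertible scalar matrix;
\item[(c)] $\T_y(\bc)\cong\O(-s)^{n-r}$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop: reduction}
For every $1\le s\le d$, the set counted in Theorem \ref{thm: main} is a union of at most $d^{O(1)}q^{e+ns}$ translates of $s$-rigid sets.
\end{prop}

\begin{prop}\label{prop: rigid}
If $S$ is $s$-rigid then $\log_q|S|=O(\eta(d)^2d^2/s)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Apply both propositions with $s=\lceil d\eta(d)\rceil$.
\end{proof}

To prove Proposition \ref{prop: rigid} we consider the first $N$ derivatives of the points of $S$. We construct a polynomial $P$ in these derivatives which vanishes to high order along the differentiated equations. The negativity in (c) forces $P$ to vanish at every point of $S$ to an order almost equal to its degree. After reduction modulo a suitable prime, this is possible only if a random point of $S$ has small entropy.

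Several ingredients have well-known sources. Differential polynomials were used in Diophantine approximation by Osgood \cite{Osg85}, and they appear in list decoding \cite{Kop15,Jer26}. We use the law of large numbers for exponents as in Roth's method and Faltings--W\"ustholz \cite{FaWu94}. Its form for jets, which rests on the divergence of $\sum1/j$, is modeled on Demailly's work on jet differentials \cite{Dem11}. Lemma \ref{lem: SZ} is an entropy version of the multiplicity Schwartz--Zippel lemma of \cite{DKSS13}.

Proposition \ref{prop: reduction} is proved in \S\ref{sec: reduction} and Proposition \ref{prop: rigid} in \S\S\ref{sec: aux}--\ref{sec: entropy}. The applications occupy \S\S\ref{sec: galois}--\ref{sec: points}.

\section{Reduction to rigid sets}\label{sec: reduction}

\begin{proof}[Proof of Proposition \ref{prop: reduction}]
We may assume $d_i\ge-1$. Keeping only a basis of the $K$-span of the $F_l$, we may also assume $m=O(1)$. Sort the solutions by the rank $r$ of the Jacobian matrix and the position of an invertible $r\times r$ submatrix. There are $O(1)$ classes, and we fix one. After renumbering, the submatrix is $J=(\partial_iF_l)_{l,i\le r}$. Define polynomials $G_l$ by
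$$(G_1,\ldots,G_r)^T=\mathrm{adj}(J)\,(F_1,\ldots,F_r)^T.$$
Every solution $x$ in the class satisfies (b), and $T_x=H^0(\T_x(\bd))$. We now adjust the degree bounds, separately for each $x$.

\emph{Lowering.} Start with $\bb=\bd$. If $\T_x(\bb)$ has a nonzero section $v$, multiply $v$ by a power of $t$ so that it remains a section and $\deg v_i=b_i$ for some $i$. Lowering $b_i$ by one lowers $h^0(\T_x(\bb))$ by exactly one. We arrive at $\bb$ with
$$-1\le b_i\le d_i,\qquad\sum(d_i-b_i)\le e,\qquad H^0(\T_x(\bb))=0.$$
The quotient $\V(\bb)/\T_x(\bb)$ embeds in $\O(O(d))^r$, so $\deg\T_x(\bb)\ge-O(d)$.

\emph{Raising.} Start with $\bb'=\bb$. All summands of $\T_x(\bb')$ have negative degree. Suppose that they are not all $\O(-1)$. Let $E\subset\F_q^n$ be the fiber at $\infty$ of $\T_x(\bb'+\mathbf1)=\T_x(\bb')(1)$, and let $E_0\subsetneq E$ consist of the values of its global sections. The space $E$ is spanned by its nonzero vectors of minimal support. Choose such a vector $\xi\notin E_0$, with support $I$. Then $E\cap\F_q^I=\F_q\xi$.

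Raise $b_i'$ by one for $i\in I$. The new bundle consists of the local sections of $\T_x(\bb'+\mathbf1)$ whose value at $\infty$ lies in $\F_q\xi$. Its degree has gone up by one. It has no nonzero global section, because $\F_q\xi\cap E_0=0$. After $O(d)$ steps we reach $\bb'\ge\bb$ with $b'_i=O(d)$ and $\T_x(\bb')\cong\O(-1)^{n-r}$.

\emph{Cutting.} Sort the solutions by $(\bb,\bb')$, which takes $d^{O(1)}$ values. Then sort them by the coefficients of $t^j$ in $x_i$ for $j>b_i+1-s$ and all $i$. This gives at most $q^{e+ns}$ subclasses. If $x^{(0)}$ belongs to a subclass, the translate of that subclass by $-x^{(0)}$ is $s$-rigid, with the polynomials $G_l(x^{(0)}+x)$ and $c_i=b_i'+1-s$.
\end{proof}

\section{Rigid sets: the auxiliary polynomial}\label{sec: aux}

In this section and the next we fix a nonempty $s$-rigid set $S$, together with $G_1,\ldots,G_r$ and $\bc$. Put
$$N=\lfloor d^{1/3}\rfloor,\qquad L=N\log N,\qquad\delta=\frac{2\log\log N}{\log N}\asymp\eta(d)^2.$$
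We use variables $X_{i,j}$ with $1\le i\le n$ and $1\le j\le N$. For $y\in R^n$ we write $Jy$ for the point $X_{i,j}=y_i^{[j]}$. For an exponent $\gamma=(\gamma_{i,j})$ put $|\gamma|_i=\sum_j\gamma_{i,j}$. The \emph{weight} of $\gamma$ is $\sum j\gamma_{i,j}$. We call $\gamma$ \emph{deficient} if $|\gamma|_i<(1-\delta)L$ for some $i$.

We also fix numbers $h_{i,j}\in[0,1]$, which will be chosen in \S\ref{sec: entropy}. All estimates are uniform in them.

\begin{lem}\label{lem: monomials}
There are $w=O(N^2)$ and a nonempty set $\Lambda$ of exponents of weight $w$ such that:
\begin{enumerate}
\item[(i)] $|\gamma|_i=L+O(N)$ for all $\gamma\in\Lambda$ and all $i$;
\item[(ii)] $\sum h_{i,j}\gamma_{i,j}=N\sum h_{i,j}/j+O(N)$ for all $\gamma\in\Lambda$;
\item[(iii)] there are at most $N^{-\log\log N+O(1)}|\Lambda|$ deficient exponents of weight $\le w$.
\end{enumerate}
\end{lem}

\begin{proof}
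Let the $\gamma_{i,j}$ be independent, with $\P(\gamma_{i,j}=a)$ proportional to $e^{-aj/N}$ for $a\ge0$. This is the usual model for random partitions \cite{Fri93}. Then $\gamma_{i,j}$ has mean $N/j+O(1)$ and variance at most $N^2/j^2$, and the expected weight is at most $nN^2$. By the inequalities of Chebyshev and Markov, with probability at least $1/2$ the exponent $\gamma$ satisfies (i) and (ii) and has weight $O(N^2)$. Hence for some $w=O(N^2)$, the set $\Lambda$ of such exponents of weight $w$ has probability $\gg N^{-2}$.

Let $\lambda=\lceil\log N\rceil$. Telescoping gives
$$\E\,e^{-\lambda|\gamma|_i/N}=\prod_{j=1}^N\frac{1-e^{-j/N}}{1-e^{-(j+\lambda)/N}}=\prod_{j=1}^\lambda\frac{1-e^{-j/N}}{1-e^{-(N+j)/N}}\le\Bigl(\frac{2\lambda}N\Bigr)^\lambda.$$
Therefore
$$\P\bigl(|\gamma|_i<(1-\delta)L\bigr)\le(2\lambda N^{-\delta})^\lambda\le(3/\log N)^{\log N}=N^{-\log\log N+O(1)}.$$
The probability of an exponent is a decreasing function of its weight. So each exponent of weight $\le w$ is at least as likely as each element of $\Lambda$, and (iii) follows.
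\end{proof}

Put $G_l=x_l$ for $r<l\le n$. Let $\Delta=\det(\partial_iG_l)_{l,i\le n}\in R[x]$, which by (b) vanishes at no point of $S$. Write $X_j=(X_{i,j})_i$ and define $U_{l,j}\in R[x][X]$, for $1\le j\le N$, by
$$G_l\Bigl(t+u,\ x+\sum_jX_ju^j\Bigr)\equiv G_l(t,x)+\sum_jU_{l,j}u^j\pmod{u^{N+1}}.$$
Then
\begin{equation}\label{eq: triangular}
U_{l,j}=\sum_i\partial_iG_l(x)X_{i,j}+W_{l,j},
\end{equation}
where $W_{l,j}$ has weight at most $j$ and involves only the $X_{i,j'}$ with $j'<j$. Thus the $U_{l,j}$ are coordinates on the polynomial ring $R[x,\Delta^{-1}][X]$.

\begin{lem}\label{lem: siegel}
There is a nonzero $P=\sum_{\gamma\in\Lambda}p_\gamma X^\gamma$, with $p_\gamma\in R$ of degree $\le d$ and without common factor, whose expansion in the coordinates $U_{l,j}$ contains no monomial with a deficient exponent.
\end{lem}

\begin{proof}
Say that an element of $R[x]$ has size $\le\sigma$ if its degree is at most $\sigma$ in $x$ and at most $\sigma d$ in $t$. The partial derivatives of the $G_l$ and the coefficients of the $W_{l,j}$ have size $O(1)$.

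We claim that for a suitable $C=O(1)$, each $\Delta^{2j-1}X_{i,j}$ is a polynomial of weight $\le j$ in the $U$'s, with coefficients in $R[x]$ of size $\le C(2j-1)$. A monomial $\prod_aX_{i_a,j_a}$ of $W_{l,j}$ has $\sum_aj_a\le j$ and all $j_a<j$, so $\sum_a(2j_a-1)\le2j-2$. The claim follows by induction, on solving (\ref{eq: triangular}) by Cramer's rule.

Hence $\Delta^{2w}P$ is a polynomial of weight $\le w$ in the $U$'s, with coefficients of size $O(w)$. The vanishing of one coefficient amounts to $O(w^{n+1}d)$ linear conditions over $\F_q$ on the $p_\gamma$. By Lemma \ref{lem: monomials}(iii) we need at most $N^{-\log\log N+O(1)}d|\Lambda|$ conditions in all. There are $(d+1)|\Lambda|$ unknowns, so a nonzero solution exists. Divide it by the greatest common divisor of its coefficients.
\end{proof}

The polynomial $P$ has degree $nL+O(N)$. The next lemma is where rigidity is used.

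\begin{lem}\label{lem: mult}
For every $y\in S$ we have $\mult_{Jy}P\ge nL-O(\delta Ld/s)$.
\end{lem}

\begin{proof}
Let $P_y\in R[Y]$ be the lowest degree homogeneous part of $P(Jy+Y)$, and let $\mu$ be its degree.

Choose a flag of subbundles $\V(\bc)=\V_0\supset\V_1\supset\ldots\supset\V_n=0$ as follows. For $l\le r$ let $\V_l$ be cut out by $\nabla G_1(y),\ldots,\nabla G_l(y)$. Then $\V_r\cong\O(-s)^{n-r}$, and we continue by dropping one summand at a time. Put $\nu_l=\deg(\V_{l-1}/\V_l)$. For $l\le r$, condition (b) shows that the $l$-th summand $\O(c_l)$ of $\V(\bc)$ lies in $\V_{l-1}$ but not in $\V_l$, so $\nu_l\ge c_l$. Thus
\begin{equation}\label{eq: nu}
\nu_l\ge-s\ \ (l\le r),\qquad\nu_l=-s\ \ (l>r),\qquad\sum\nu_l=\sum c_i.
\end{equation}

For $g\in GL_n(K)$ define linear coordinates $Y^g_{l,j}$ by
$$\sum_jY^g_ju^j\equiv g(t+u)\sum_jY_ju^j\pmod{u^{N+1}}.$$
The inverse substitution is given by $g^{-1}$. Call $g$ \emph{adapted} if for each $l$ its first $l$ rows cut out the generic fiber of $\V_l$. Order the variables by $l$ and then by $j$, and order monomials lexicographically, with larger indices dominant.

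Any two adapted matrices have the form $g$ and $bg$ with $b$ lower triangular. Then $Y^{bg}_{l,j}$ is $b_{ll}Y^g_{l,j}$ plus a combination of smaller variables. So the leading exponent $\gamma$ of $P_y$ in the coordinates $Y^g$ is the same for all adapted $g$, and the leading coefficients satisfy
\begin{equation}\label{eq: lc}
\lc_g=\lc_{bg}\prod_lb_{ll}^{|\gamma|_l}.
\end{equation}
We make three choices of an adapted matrix.

First take $g$ with first $r$ rows $\nabla G_l(y)$. Substitute $x=y$ and $X=Jy+Y$ in $U_{l,j}$, for $l\le r$. The result has constant term $(G_l(y))^{[j]}=0$ and linear part $Y^g_{l,j}$. So these polynomials, together with the $Y^g_{l,j}$ for $l>r$, are formal coordinates at $Y=0$. By Lemma \ref{lem: siegel}, $P(Jy+Y)$ lies in the product over $l\le r$ of the ideals $(U_{l,1},\ldots,U_{l,N})^{\lceil(1-\delta)L\rceil}$. Passing to lowest degree parts, we get
\begin{equation}\label{eq: normal}
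|\gamma|_l\ge(1-\delta)L\qquad(l\le r).
\end{equation}

Next take an adapted $g_0\in GL_n(R)$. Since $P_y$ has coefficients in $R$, so does its expression in the $Y^{g_0}$. Hence $\deg\lc_{g_0}\ge0$.

Finally take an adapted $g_\infty$ with $g_\infty\,\mathrm{diag}(t^{c_1},\ldots,t^{c_n})\in GL_n(\O_\infty)$. The entries in row $i$ of $g_\infty^{-1}$ have degree $\le c_i$. The same holds for their Hasse derivatives and for the $y_i^{[j]}$. Expanding $P(Jy+Y)$ in the $Y^{g_\infty}$ and using Lemma \ref{lem: monomials}(i), we obtain
$$\deg\lc_{g_\infty}\le d+\max_{\gamma'\in\Lambda}\sum_ic_i|\gamma'|_i=L\sum c_i+O(Nd).$$

Write $g_0=bg_\infty$. The $l$-th rows of $g_0$ and $g_\infty$ trivialize $\V_{l-1}/\V_l$ over $R$ and over $\O_\infty$ respectively, so $\deg b_{ll}=\nu_l$. By (\ref{eq: lc}),
$$\sum\nu_l|\gamma|_l\le L\sum c_i+O(Nd).$$
On the other hand $\sum|\gamma|_l=\mu$, so (\ref{eq: nu}) and (\ref{eq: normal}) give
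$$\sum\nu_l|\gamma|_l=\sum(\nu_l+s)|\gamma|_l-s\mu\ge(1-\delta)L\Bigl(\sum c_i+ns\Bigr)-s\mu.$$
Since $N=O(\delta L)$, it follows that $s\mu\ge nsL-O(\delta Ld)$.
\end{proof}

\section{Rigid sets: bounding $|S|$}\label{sec: entropy}

We write $\Ent$ for Shannon entropy to base $q$. Let $y$ be uniform in $S$, and put $\log_q|S|=\rho d$. For a prime $\pi\in R$ of degree $N$, with root $\theta\in\F_{q^N}$, put $z_{i,j}=y_i^{[j]}(\theta)$. Order the pairs $(i,j)$, $1\le j\le N$, first by $j$ and then by $i$. Define
\begin{equation}\label{eq: h}
h_{i,j}=\frac1N\Ent\bigl(z_{i,j}\mid z_{i',j'}\text{ for all earlier }(i',j')\bigr)\in[0,1].
\end{equation}

\begin{lem}\label{lem: prime}
For some $\pi$ we have $n+\sum h_{i,j}/j\gg\rho\log N$.
\end{lem}

\begin{proof}
Let $1\le j\le N+1$. Since $\deg y_i=O(d)$ and $jN\le d$, there is an integer $a=O(d/jN)$ such that $y$ is determined by its residues modulo the $j$-th powers of any $a$ distinct primes of degree $N$. There are at least $q^N/2N\ge a$ such primes. By subadditivity of entropy, averaged over all sets of $a$ primes, a uniformly random $\pi$ satisfies
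$$\E_\pi\Ent(y\bmod\pi^j)\ge\rho d/a\gg\rho jN.$$

Put $\sigma_j=\sum_{j'\le j}\sum_ih_{i,j'}$. The residue $y\bmod\pi^{j+1}$ is determined by $y(\theta)$ and the $z_{i,j'}$ with $j'\le j$. So its entropy is at most $N(n+\sigma_j)$, and $\E_\pi(n+\sigma_j)\gg\rho j$. By partial summation,
$$n+\sum_{i,j}\frac{h_{i,j}}j\ge\sum_{j=1}^N\frac{n+\sigma_j}{j(j+1)}.$$
The average of the right side over $\pi$ is $\gg\rho\log N$.
\end{proof}

\begin{lem}\label{lem: SZ}
Let $z=(z_1,\ldots,z_M)$ be a random point of $\F_{q^N}^M$, and put $h_v=\Ent(z_v\mid z_1,\ldots,z_{v-1})/N$. Every nonzero $Q\in\F_{q^N}[Z_1,\ldots,Z_M]$ contains a monomial $Z^\gamma$ such that
$$\E\,\mult_zQ\le\sum_v\gamma_v(1-h_v+1/N).$$
\end{lem}

\begin{proof}
We use induction on $M$, the case $M=0$ being trivial. Write $z=(z',z_M)$. Let $\gamma_M$ be the degree of $Q$ in $Z_M$, and let $Q_0$ be its leading coefficient. Given $z'$, choose a monomial of degree $\mult_{z'}Q_0$ occurring in $Q_0(z'+Y)$. Its coefficient in $Q(z'+Y,Z_M)$ is a polynomial $\phi(Z_M)$ of degree $\gamma_M$, and
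$$\mult_zQ\le\mult_{z'}Q_0+\mult_{z_M}\phi.$$
Since $\phi$ depends only on $z'$, the last term has expectation at most $\gamma_M\beta$, where $\beta=\E\max_a\P(z_M=a\mid z')$. Here $1-\beta$ is the least probability of error in guessing $z_M$ from $z'$. Fano's inequality \cite[\S2.10]{CoTh06} states that $\Ent(z_M\mid z')\le\log_q2+(1-\beta)N$. Hence $\beta\le1-h_M+1/N$. Now apply the induction hypothesis to $Q_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: rigid}]
Choose $\pi$ as in Lemma \ref{lem: prime}, and construct $\Lambda$ and $P$ using the numbers (\ref{eq: h}). The reduction of $P$ modulo $\pi$ is nonzero, and orders of vanishing do not decrease under reduction. By Lemmas \ref{lem: mult} and \ref{lem: SZ} there is $\gamma\in\Lambda$ with
$$nL-O(\delta Ld/s)\le\sum\gamma_{i,j}(1-h_{i,j}+1/N).$$
By Lemma \ref{lem: monomials} the right side is $nL-N\sum h_{i,j}/j+O(N)$. Thus Lemma \ref{lem: prime} gives $\rho L\ll\delta Ld/s+N$, so $\rho\ll\delta d/s$.
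\end{proof}

\section{Polynomials with square discriminant}\label{sec: galois}

We now prove Theorem \ref{thm: galois}. Implicit constants depend only on $n$. Fix $f$ with $0\ne\disc f=\const\cdot\square$. Let $A=K[x]/(f)$ and let $\alpha\in A$ be the class of $x$. A prime denotes $d/dt$, extended to $A$. All ramification in $A$ is tame, because $p>n$. Let $B$ be the monic product of the ramified primes of $R$.

The tangent space of the equation $\disc f=cy^2$ can be too large. We therefore add unknowns which force deformations to preserve the ramification, in the spirit of the equiclassical deformations of \cite{DiHa88}.

\subsection{The system of equations}

Let $A_0$ and $A_\infty$ be the integral closures in $A$ of $\O_0=R$ and of $\O_\infty$. Put $\alpha_0=\alpha$, $\alpha_\infty=t^{-d}\alpha$, $B_0=B$ and $B_\infty=1/t$. For $v\in\{0,\infty\}$ there is a unique $\O_v$-basis $(\omega^v_j)$ of $A_v$ such that
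\begin{equation}\label{eq: hermite}
\alpha_v^i=\sum_{j\le i}M^v_{ij}\,\omega_j^v\qquad(0\le i<n),
\end{equation}
with $M^v$ in Hermite normal form. This means that the entries of $M^0$ are polynomials in $t$ and its diagonal entries are monic, that the entries of $M^\infty$ are polynomials in $1/t$ and its diagonal entries are powers of $1/t$, and that in each row the diagonal entry has strictly the largest degree in that variable. All these degrees are $O(d)$, since $(\det M^v)^2$ divides the discriminant of $\alpha_v$ in $\O_v$.

Let $\mathcal M$ be the set of integers $\max(0,\lceil\deg\alpha\rceil)$, where $\deg\alpha$ is taken at each place above $\infty$ and is normalized by $\deg t=1$. Since $q>n$, for each $m\in\mathcal M$ we can choose $c_m\in\F_q$ such that $u_m=(t^{-m}\alpha-c_m)^{-1}$ lies in $A_\infty$.

Now regard $f,B,M^0,M^\infty$ as unknowns, with the degrees and leading terms of $B$ and of the diagonal entries fixed. We multiply the entries of $M^\infty$ by powers of $t$ to make them polynomials in $t$. Let $\Lambda_v$ be the $\O_v$-span of the elements $\omega_j^v$ defined by (\ref{eq: hermite}), and let $\Lambda_v^\vee$ be its dual for the trace form. We impose the conditions
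\begin{equation}\label{eq: conditions}
\Lambda_v\text{ is a ring},\qquad B_v\Lambda_v^\vee\subset\Lambda_v\qquad(v=0,\infty),\qquad u_m\in\Lambda_\infty\qquad(m\in\mathcal M).
\end{equation}
They hold at our point, the second by tameness.

These conditions say that $O(1)$ rational functions $\Phi_1/\Phi_2$ of the unknowns lie in $R$ or in $\O_\infty$. The $\Phi_i$ have degree $O(1)$ in the unknowns and $O(d)$ in $t$, and $\Phi_2\ne0$ at our point. We encode $\Phi_1/\Phi_2\in R$ by a new unknown $z$ with $\Phi_1=z\Phi_2$. We encode $\Phi_1/\Phi_2\in\O_\infty$ by new unknowns $z_i=\Phi_i$, both of degree at most that of $\Phi_2$ at our point.

We obtain a system to which Theorem \ref{thm: main} applies. As $f$ varies, only $(qd)^{O(1)}$ systems occur. A tangent vector is determined by the deformation of $(f,B,M^0,M^\infty)$ that it defines over $\F_q[\epsilon]$, $\epsilon^2=0$, and this deformation satisfies (\ref{eq: conditions}).

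Let $W$ be the space of pairs $(\xi,\beta)\in R\times A$ such that
$$\deg\xi<\deg B,\qquad\beta-\xi\alpha'\in A_0,\qquad\deg\beta\le\max(0,\deg\alpha)+1\ \text{ at each place above }\infty.$$

\begin{lem}\label{lem: tangent}
The tangent space of the system embeds in $W$.
\end{lem}

\begin{proof}
Since $A/K$ is \'etale, the deformed algebra is canonically $A[\epsilon]$, and $x$ becomes $\alpha+\epsilon\beta$ for some $\beta\in A$. Write the deformation of $B$ as $B+\epsilon\dot B$. Define $\xi$ by $\dot B\equiv\xi B'\pmod B$ and $\deg\xi<\deg B$. Let $\sigma$ be the automorphism $a\mapsto a+\epsilon\xi a'$ of $A[\epsilon]$. We claim that
\begin{equation}\label{eq: claim}
\Lambda_0=\sigma(A_0[\epsilon]),\qquad\Lambda_\infty=A_\infty[\epsilon].
\end{equation}

The map $\sigma$ preserves $R[\epsilon]$, commutes with the trace, and sends $B$ to a unit multiple of $B+\epsilon\dot B$. So in proving the first equality we may assume $\xi=\dot B=0$. Both equalities are local. Extend the constants to $k=\overline\F_q$ and complete at a point of $\P^1$ with uniformizer $\tau$. Idempotents lift, so it suffices to treat a ring $\Lambda$ deforming one factor $k[[z]]$, where $z^e=\tau$. We know that $\tau\Lambda^\vee\subset\Lambda$.

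The ring $\Lambda$ is generated over $k[[\tau]][\epsilon]$ by a lift $\tilde z=z+\epsilon\zeta$. We have $\tilde z^e=\tau+\epsilon a(z)$ with $a=ez^{e-1}\zeta\in k[[z]]$. After changing the lift, $a$ is a polynomial of degree $\le e-2$. The minimal polynomial of $\tilde z$ is $\phi(Z)=Z^e-\tau-\epsilon a(Z)$, and $\Lambda^\vee=\phi_Z(\tilde z)^{-1}\Lambda$ by Euler's formula. So $\phi_Z(\tilde z)$ divides
$$e\tau-\tilde z\phi_Z(\tilde z)=\epsilon(za_z-ea).$$
Hence $z^{e-1}$ divides $za_z-ea=\sum_{i\le e-2}(i-e)a_iz^i$. As $e<p$, this forces $a=0$. Thus $z\in\Lambda$, which proves (\ref{eq: claim}).

By (\ref{eq: claim}) and the uniqueness of the Hermite normal form, the pair $(\xi,\beta)$ determines the tangent vector. From $\alpha+\epsilon\beta\in\Lambda_0$ we get $\beta-\xi\alpha'\in A_0$. From the last condition in (\ref{eq: conditions}) we get $t^{-m}\beta u_m^2\in A_\infty$. At a place above $\infty$ take $m=\max(0,\lceil\deg\alpha\rceil)$. Then $u_m$ is a unit there, so $\deg\beta\le m$.
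\end{proof}

\subsection{The dimension of $W$}

We use a quadratic form defined by residues, as in Mumford's treatment of theta characteristics \cite{Mum71}.

\begin{lem}\label{lem: residue}
$\dim W\le\frac{n+1}2d+2n$.
\end{lem}

\begin{proof}
Write $B=B_1B_2$, where $B_1$ is the product of the primes of $B$ that divide $\disc f$ exactly twice. The primes of $B_2$ divide $\disc f$ at least four times, so
\begin{equation}\label{eq: B}
2\deg B_1+4\deg B_2\le\deg\disc f\le(2n-2)d.
\end{equation}
At the primes of $B_1$ the order $R[\alpha]$ is maximal, since otherwise they would be unramified.

Extend the constants to $k=\overline\F_q$. Let $C$ be the smooth projective curve, possibly disconnected, attached to $A$. The polar divisor $D$ of $\alpha$ lies above $\infty$ and has degree $\le d$. Let $W_0\subset W$ be the subspace where $B_2\mid\xi$ and $\deg\beta\le\max(0,\deg\alpha)-1$ at each place above $\infty$. Its codimension is at most $\deg B_2+2n$.

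Choose $c\in k$ outside a suitable finite set. For $(\xi,\beta),(\xi^*,\beta^*)\in W_0$ consider the differential
$$\omega=\frac{\beta\beta^*\,dt}{\alpha-c}.$$
It has poles of three kinds.

\emph{Above a root $t_0$ of $B_1$.} Here $\alpha'dt=d\alpha$ and $(t-t_0)\alpha'$ are regular. So the residues above $t_0$ add up to $\xi(t_0)\xi^*(t_0)\kappa(c)$, where
$$\kappa(c)=\sum_{P\mid t_0}\mathrm{Res}_P\frac{\alpha'\,d\alpha}{\alpha-c}.$$
By maximality the values $\alpha(P)$ are distinct, and $\alpha-\alpha(P)$ is a uniformizer at each ramified $P$. At such a point $\alpha'$ has a pole, and its term in $\kappa$ is a nonzero polynomial in $1/(c-\alpha(P))$ without constant term. The other terms vanish. So $\kappa$ is a nonzero rational function, and we may assume $\kappa(c)\ne0$.

\emph{Along the zero divisor $D_c$ of $\alpha-c$.} We may assume that $D_c$ avoids the points above $B$ and above $\infty$. The residues there define a nondegenerate form on $H^0(\O_{D_c})$, a space of dimension $\deg D\le d$, evaluated at the restrictions of $\beta$ and $\beta^*$.

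\emph{At a point $P$ above $\infty$.} Let $z$ be a uniformizer, $e$ the ramification index and $m$ the multiplicity of $P$ in $D$. Write $\beta=z^{e-m}\phi$ and $\beta^*=z^{e-m}\phi^*$ with $\phi,\phi^*\in k[[z]]$. Then $\omega$ is a fixed unit times $\phi\phi^*z^{e-m-1}dz$. Its residue is a nondegenerate form on $k[z]/(z^{m'})$, where $m'=\max(0,m+1-e)\le m$. If $\phi\equiv0\pmod{z^{m'}}$, then $\beta$ vanishes at $P$.

We have thus mapped $W_0$ to a nondegenerate quadratic space of dimension at most $\deg B_1+2d$. The image is totally isotropic by the residue theorem. An element of the kernel has $\xi=0$, and its $\beta$ is regular on $C$ and vanishes above $\infty$. So the map is injective, and $\dim W_0\le\frac12\deg B_1+d$. The lemma now follows from (\ref{eq: B}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: galois}]
Apply Theorem \ref{thm: main} to each of the $(qd)^{O(1)}$ systems. By Lemmas \ref{lem: tangent} and \ref{lem: residue}, there are at most $q^{\frac{n+1}2d+O(d\eta(d))}$ polynomials with $0\ne\disc f=\const\cdot\square$. Divide by $q^{n(d+1)}$.
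\end{proof}

\section{Rational points}\label{sec: points}

\subsection{Free points}

\begin{proof}[Proof of Theorem \ref{thm: free}]
Embed $X$ in $\P^m$ and fix generators $F_l$ of its homogeneous ideal. A point with $h(x)\le d$ is given by a line bundle $\mathcal L$ on $C$ of degree $O(d)$ and a generating tuple $x\in H^0(\mathcal L)^{m+1}$.

Fix a finite map $\pi:C\to\P^1$. Then $\mathcal L\cong\mathcal L_0\otimes\pi^*\O(a)$, where $0\le a=O(d)$ and $\mathcal L_0$ belongs to a fixed finite set. Fix a rational trivialization of each $\mathcal L_0$ and a splitting of $\pi_*\mathcal L_0$. This gives a basis of $\F_q(C)$ over $K$ in which $H^0(\mathcal L)^{m+1}$ is a space $V(\bd)$. In this basis the equations $F_l=0$ become a fixed system over $R$, and
$$T_x=\{v\in H^0(\mathcal L)^{m+1}:\nabla F_l(x)\cdot v=0\text{ for all }l\}.$$

By the Euler sequence $\dim T_x\le1+h^0(\T'_x)$, where $\T_x'$ is the subbundle of $x^*T_{\P^m}$ whose generic fiber is the tangent space of $X$ at $x$. There is a fixed divisor $E$ on $C$ with $\T'_x\subset x^*\T(E)$ for all $x$. To see this, cover by finitely many affine open sets a model that dominates the given one and maps to $\P^m$. On the generic fiber of each of them the inclusion $T_X\subset T_{\P^m}|_X$ has a retraction, since $X$ is smooth, and these finitely many retractions have bounded vertical poles.

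Hence $\dim T_x\le h^0(x^*\T)+O(1)$. The first assertion follows from Theorem \ref{thm: main}, on summing over the $O(d)$ line bundles $\mathcal L$.

If $x$ is free, then $h^1(x^*\T)=O(1)$ by Serre duality, so $h^0(x^*\T)=\deg x^*\T+O(1)$. For Fano $X$ the function $\deg x^*\T$ is a height attached to the ample bundle $-K_X$. This gives the second assertion.
\end{proof}

\subsection{Cubic surfaces}

Let $X$ be given by $F\in R[x_0,\ldots,x_3]$, and let $U$ be the complement of its lines. Implicit constants may now depend on $X$ and on a fixed $0<\varepsilon<1/3$. We represent points by primitive vectors in $R^4$ and write $h(x)=\max\deg x_i$.

Let $x\in U(K)$ with $h(x)=h$. It is a nowhere vanishing section of the subbundle $\widehat\T\subset\O(h)^4$ cut out by $\nabla F(x)$. The Gauss map of $X$ is a morphism, so the point $\nabla F(x)$ has height $2h+O(1)$. Therefore
$$\widehat\T/\O x\cong\O(a)\oplus\O(b),\qquad a\ge b,\qquad a+b=h+O(1).$$
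Call $x$ \emph{unbalanced} if $a>(1+\varepsilon)h$. For the other points $h^0(\widehat\T)\le(1+\varepsilon)h+O(1)$, so by Theorem \ref{thm: main} there are at most $q^{(1+\varepsilon)h+o(h)}$ of them.

Now let $x$ be unbalanced and let $h$ be large, so that $b<0$. The preimage $E\subset\widehat\T$ of $\O(a)$ has rank $2$ and degree $a$. It defines a line $\ell\not\subset X$ tangent to $X$ at $x$. Write $\ell\cap X=2x+x'$, with $x'\in X(K)$.

\begin{lem}\label{lem: descent}
We have $h(x')\le(1-3\varepsilon)h+O(1)$. Each $x'$ arises from at most $q^{o(h)}$ unbalanced points with $h(x)=h$, uniformly in $x'$.
\end{lem}

\begin{proof}
Splitting $E$, we get a basis $w_1,w_2$ of the lattice of integral vectors on $\ell$ such that $\deg(u_1w_1+u_2w_2)=\max(\deg u_i+e_i)$, where $e_1+e_2=2h-a$. On $K[u_1,u_2]$ consider the Gauss valuation that extends $\deg$ and gives $u_i$ degree $-e_i$. The binary cubic $F(u_1w_1+u_2w_2)$ has degree at most $O(1)$ for this valuation. By Gauss's lemma it is a nonzero element of $R$ times $\lambda_x^2\lambda_{x'}$, where $\lambda_y$ is the primitive linear form vanishing at $y$. The form $\lambda_y$ has degree $h(y)-e_1-e_2$. Hence
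$$2h+h(x')\le3(2h-a)+O(1),$$
which gives the first assertion. In particular $x'\ne x$.

Fix $x'$. The points in question solve the system $F(x)=\nabla F(x)\cdot x'=0$ with $\deg x_i\le h$. A tangent vector of this system is a section of $\widehat\T$, and hence of $E$, since $b<0$. So it lies in the $K$-span of $x$ and $x'$. On this span $F(\lambda x+\mu x')=\kappa\lambda\mu^2$ with $\kappa\ne0$, and the second equation reads $2\kappa\lambda\mu=0$. As $q$ is odd, the tangent vector is a multiple of $x$. So the tangent space has dimension $1$, and Theorem \ref{thm: main} applies.
\end{proof}

The residual point $x'$ may lie on a line of $X$, and lines contain too many points. We treat this case with the associated conic bundle, as in \cite{HB97}.

\begin{lem}\label{lem: line}
Let $\ell_0\subset X$ be a line defined over $K$. At most $q^{h+o(h)}$ unbalanced points with $h(x)=h$ have $x'\in\ell_0$.
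\end{lem}

\begin{proof}
A fixed linear change of variables alters $h$, $h(x')$ and $\deg E$ by $O(1)$. So we may assume that $\ell_0$ is $x_2=x_3=0$, with $\deg E\ge h$. Write $x=(x_0,x_1,ys_0,ys_1)$, where $s_0,s_1$ are coprime, and put $m=\max\deg s_i$. Then
$$F(x_0,x_1,ys_0,ys_1)=yQ_s(x_0,x_1,y),$$
and $x$ lies on the conic $Q_s=0$. This conic is smooth, because $x\in U$.

We view $x$ as a nowhere vanishing section of the subbundle $\V=\O(h)^2\oplus\O(h-m)$ of $\O(h)^4$. The Hessian matrix $A$ of $Q_s$ is a map $\V\to\V^\vee(2h+m+c)$, where $c=\deg_tF$. Let $Z$ be the zero divisor on $\P^1$ of the section $Ax$, and put $z=\deg Z$. Since $x'\in\ell_0$, the line $\ell$ is the tangent to the conic at $x$. So $E$ is the kernel of $Ax:\V\to\O(2h+m+c)$, and
\begin{equation}\label{eq: degE}
\deg E=h-2m+z-c.
\end{equation}

\emph{Suppose that $m>h/2$.} The two nontrivial coordinates of $x'$ are, up to order and sign, the first two coordinates of $Ax$. These are sections of $\O(h+m+c)$ vanishing on $Z$. By (\ref{eq: degE}),
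$$h(x')\le h+m+c-z=2h-m-\deg E\le h/2.$$
There are $O(q^h)$ such points $x'$ on $\ell_0$, and Lemma \ref{lem: descent} finishes this case.

\emph{Suppose that $m\le h/2$.} There are $O(q^{2m})$ choices of $s$. The divisor $Z$ is contained in the divisor of $\det A$, which has degree $O(h)$. So by the divisor bound there are $q^{o(h)}$ choices of $Z$. Fix $s$ and $Z$, and apply Theorem \ref{thm: main} to the system
$$Q_s(x)=0,\qquad Ax=w,\qquad x\in H^0(\V),\qquad w\in H^0\bigl(\V^\vee(2h+m+c)(-Z)\bigr).$$
A tangent vector is given by a section $v$ of $E$ such that $Av$ vanishes on $Z$.

As $X$ is smooth, $Q_s$ has rank at least $2$ for every $s\in\P^1(\overline K)$. By the Nullstellensatz, the common zero divisor $Z_0$ of the $2\times2$ minors of $A$ therefore has degree $O(1)$. Both $Av$ and $Ax$ vanish on $Z$. Putting $A$ in Smith normal form at each point, we see that the zero divisor of $v\wedge x$ is at least $Z-Z_0$. So the image of $v$ in the line bundle $E/\O x$ has at least $z-O(1)$ prescribed zeros. By (\ref{eq: degE}) the tangent space has dimension at most $h-2m+O(1)$.

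Each pair $(s,Z)$ thus contributes at most $q^{h-2m+o(h)}$ points. Summing over $Z$, $s$ and $m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cubic}]
Let $\mathcal N(h)$ be the number of $x\in U(K)$ with $h(x)\le h$, and put
$$\vartheta=\limsup_{h\to\infty}\frac{\log_q(1+\mathcal N(h))}h\le4.$$
Each of the $27$ lines that is not defined over $K$ contains at most one rational point. Combining the count of the points that are not unbalanced with Lemmas \ref{lem: descent} and \ref{lem: line}, we get
$$\mathcal N(h)-\mathcal N(h-1)\le q^{(1+\varepsilon)h+o(h)}+q^{o(h)}\mathcal N\bigl((1-3\varepsilon)h+O(1)\bigr).$$
Hence $\vartheta\le\max(1+\varepsilon,(1-3\varepsilon)\vartheta)$, which forces $\vartheta\le1+\varepsilon$. Since $\varepsilon$ is arbitrary, $\vartheta\le1$.
\end{proof}

\end{document}
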